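\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
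\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\cHom}{\mathcal{H}om}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\tw}[1]{\langle #1\rangle}

\begin{document}

\title{Jacquet--Langlands cycles over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that over a global function field the Jacquet--Langlands
correspondence between $\GL(n)$ and division algebras is induced, on the
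cohomology of modular varieties, by algebraic cycles. This holds for every $n$,
every level and every characteristic. We deduce the Tate conjecture, in all
codimensions, for the product of two projective modular varieties of
$\cD$-elliptic sheaves with the same rational pole. For $n=2$ we obtain the
Jacquet--Langlands isogeny without using the isogeny theorem.
\end{abstract}

\maketitle

\section{Introduction}

The Jacobian of a Shimura curve over $\Q$ is isogenous to a factor of a modular
Jacobian \cite{Ribet}. Two facts go into this. The Jacquet--Langlands
correspondence matches the Galois representations of the two curves, and an
isogeny theorem converts the match into a morphism. For modular varieties of
higher dimension the first fact persists and produces Tate classes on products,
but the second is missing. In the case of Hilbert modular forms, Ichino and
Prasanna \cite{IP} realized the correspondence by Hodge classes, which are not
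known to be algebraic. In this paper we prove algebraicity over function fields,
for $\GL(n)$ with $n$ arbitrary.

\vspace{0.1in}

Let $C$ be a smooth, projective, geometrically connected curve over $\F_q$, with
function field $F$ and adele ring $\A$. Let $G_F$ be the absolute Galois group.
Fix a place $\infty$ of degree one and a prime $\ell\nmid q$. Let $n\geq 2$, and
let $D$ be either $M_n(F)$ or a central division algebra of dimension $n^2$ over
$F$ which splits at $\infty$. Fix a maximal $\cO_C$-order $\cD$ in $D$. For a
non-zero effective divisor $I$ on $C-\infty$, let $X_I$ be the modular variety
of $\cD$-elliptic sheaves of level $I$ with pole $\infty$, taken modulo the
shift of indices \cite{LRS}. It is smooth of dimension $n-1$ over $F$. For
$\cD=M_n(\cO_C)$ it is the Drinfeld modular variety $X_I^{\mathrm{Dr}}$ of
\cite{Drinfeld}. For a division algebra it is projective.

\begin{notn}
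We write $H^m(X)$ for $H^m(X_{\bar F},\Ql)$, and similarly with compact
supports. Cycles have coefficients in $\Ql$ unless we say otherwise. Let
$\cA(D)$ be the set of cuspidal automorphic representations $\Pi$ of
$D^\times(\A)$ such that $\Pi_\infty$ is the Steinberg representation. Let
$\Pi^I$ be the subspace fixed by the principal congruence subgroup of level $I$
away from $\infty$ and by the Iwahori subgroup at $\infty$. For a Hecke module
$H$ of level $I$, let $H[\Pi]$ be the sum of the submodules isomorphic to
$\Pi^I$. When two algebras $D_1,D_2$ and two levels $I_1,I_2$ are given, the
corresponding varieties are $X_1,X_2$.
\end{notn}

For $n=2$ and $F=\F_q(T)$, Papikian \cite[Thm.~7.1]{Pap} showed that the
Jacobian of a modular curve of $\cD$-elliptic sheaves is a quotient of a
Drinfeld modular Jacobian. The kernels of the resulting isogenies are studied in
\cite{Pap} and \cite{PW}. The existence proof rests on the isogeny theorem of
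Zarhin and Mori. It does not construct a correspondence, and it has no analogue
for $n\geq 3$. Our main results are the following.

\begin{thm}\label{thmMain}
Let $D_1,D_2$ be algebras of dimension $n^2$ as above, with $D_2$ a division
algebra. Let $\Pi_1\in\cA(D_1)$ and $\Pi_2\in\cA(D_2)$ be isomorphic at almost
all places, with $\Pi_j^{I_j}\neq 0$. There is an algebraic cycle $Z$ of
codimension $n-1$ on $X_1\times X_2$, defined over $F$, which induces a non-zero
map
$$
Z_*:H_c^{n-1}(X_1)[\Pi_1]\longrightarrow H^{n-1}(X_2)[\Pi_2].
$$
\end{thm}

If $D$ is a division algebra, then $H^*(X_I)$ is the direct sum of a part
spanned by algebraic classes and of
$H_{\mathrm{cusp}}(X_I)=\bigoplus_{\Pi\in\cA(D)}H^{n-1}(X_I)[\Pi]$.

\begin{thm}\label{thmDr}
Let $D$ be a division algebra. For every $I$ there are a level $I'$ and a cycle
with rational coefficients on $X^{\mathrm{Dr}}_{I'}\times X_I$, defined over
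$F$, which induces a surjection
$H_c^{n-1}(X^{\mathrm{Dr}}_{I'})\to H_{\mathrm{cusp}}(X_I)$.
\end{thm}

\begin{thm}\label{thmTate}
Let $D_1,D_2$ be division algebras split at $\infty$, of any dimensions. The
Tate conjecture holds for $X_1\times X_2$ in every codimension and over every
finite extension of $F$. Numerical and $\ell$-adic homological equivalence
coincide on $(X_1\times X_2)_{\bar F}$.
\end{thm}

For $D_1=D_2$ these cycles are supplied by Hecke correspondences. Spie\ss\
\cite{Spiess} showed that moving the pole, with a matching change of the
algebra, gives a twist of the same variety. For Shimura varieties, Xiao and Zhu
\cite{XZ} and van den Hove \cite{vdH} realized certain Jacquet--Langlands
transfers by correspondences between special fibers. As far as we know, for
$n\geq 3$ and general $D_1,D_2$ no cycle as in Theorem \ref{thmMain} has been
constructed before. Since we work with rational motives, we obtain no
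information on the kernel of the isogeny when $n=2$. We also do not treat
products of three or more factors.

\vspace{0.1in}

We outline the proof. The variety $X_j$ is the intersection of a Hecke
correspondence with the graph of Frobenius on a stack $\cB_j$ of
$\cD_j$-bundles. A motive $\cK$ on $\cB_1\times\cB_2$ gives a cycle on
$X_1\times X_2$, as a trace, if it is defined over $\F_q$ and if a Hecke
modification of $\cK$ in the first variable can be traded for one in the second.
Over $\overline\F_q$ both algebras split, and the second property holds for
translates of the diagonal. These are not defined over $\F_q$. We take instead
for $\cK$ the motive which computes the $d$th coefficient of the Rankin--Selberg
$L$-function. In Sections \ref{SecPoinc} and \ref{SecRS} we show that for large
$d$ it is built, over $\overline\F_q$, from translates of the diagonal and from
Eisenstein series. In Section \ref{SecInfty} we remove the Eisenstein series by
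means of weights and the Steinberg condition, and we compute the resulting cycle
on the fiber at $\infty$. The theorems are deduced in Section \ref{SecJL}.

Several ingredients come from elsewhere. The motive $\cK$ is a two-variable form
of the averaging functor of Frenkel, Gaitsgory and Vilonen \cite{FGV2}, which
builds on Laumon's construction \cite{Laumon}. The Rankin--Selberg method was
geometrized by Lysenko \cite{Lys1,Lys2} for unramified $\ell$-adic local
systems. Proposition \ref{propRS} is a version for motives with level structure,
and it treats the level by the approximations to Whittaker vectors of Rodier
\cite{Rodier} and Howe. Hrushovski and Kazhdan \cite{HK} compared division
algebras by splitting them over $\overline\F_q$. Algebraic cycles on stacks of
shtukas were obtained as traces of motivic correspondences by Feng and Khan
\cite{FK}, following Feng, Yun and Zhang.


\section{Preliminaries}\label{SecPrelim}

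\subsection{Motives}\label{ssMot}
For a scheme $S$ of finite type over a field containing $\F_q$, let $\DM(S)$ be
the category of constructible Beilinson motives with coefficients in $\Ql$
\cite{CD}. It has the six operations, and the $\ell$-adic realization commutes
with them \cite{CD2}. An object is zero if its fibers at all geometric points
are zero. The functor $\DM$ is continuous, i.e., it takes limits of schemes with
affine transition maps to colimits. The formalism extends to algebraic stacks by
smooth descent \cite[App.~A]{Khan}.

We denote the unit by $\one$, the dualizing object by $\omega_S$, and Verdier
duality by $\DD$. Put $M\tw r=M(r)[2r]$, and write $M\sim M'$ if
$M\cong M'\tw r$ for some $r$. We have
$\Hom(\one\tw r,\omega_S)=\CH_r(S)$. For a point $z$ of a stack, put
$\delta_z=z_!\one$. Over $\F_q$ there are natural isomorphisms
$\Frob^*M\cong M$ and $\DD M\boxtimes M\cong\cHom(\pr_1^*M,\pr_2^!M)$; see
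\cite{Cisinski} and \cite{JY}. Traces on stalks are taken in the $\ell$-adic
realization.

For a regular function $\phi$, let $\cL(\phi)$ be the pull-back of the
Artin--Schreier motive attached to a fixed non-trivial additive character
\cite[\S3]{CHS}. It is multiplicative in $\phi$, and its cohomology with compact
supports vanishes when $\phi$ is a non-zero linear form on a vector space. In
particular, if $x$ is the coordinate on the affine line, then
\begin{equation}\label{eqAS}
M\boxtimes\cL(cx)\cong M\boxtimes\one\ \text{ and }\ c\neq0
\quad\Longrightarrow\quad M=0.
\end{equation}

For $S$ quasi-projective over $\F_q$, the category $\DM(S)$ has a bounded weight
structure \cite{Hebert,Bon2}. Objects of weight $0$ are called \textit{pure}.
The functors $f^*,f_!$ preserve weights $\leq0$, and $f_*,f^!$ preserve weights
$\geq0$. The twist $\tw1$ preserves weights, and $[1]$ raises them by one. There
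are no non-zero maps from weights $\leq r$ to weights $>r$. The \textit{weight
complex} functor \cite{Bon1} is an exact functor from $\DM(S)$ to the bounded
homotopy category of pure objects. It is the identity on pure objects and
commutes with weight-exact functors. If $M^\bullet$ is a weight complex of $M$,
then $[M]=\sum(-1)^k[M^k]$ in the Grothendieck group.

\subsection{Modular varieties of $\cD$-elliptic sheaves}\label{ssDES}
Assume that $I$ contains the places where $D$ ramifies. Put $C'=C-I$ and
$C^\circ=C'-\infty$. An inclusion of locally free right $\cD$-modules of rank
one on $C\times S$ is \textit{elementary} at $t:S\to C'$ if its cokernel is a
vector bundle of rank $n$ on the graph of $t$.

Let $\cB$ be the smooth stack of chains $\cE=(\cE_i)_{i\in\Z}$ of such modules,
with $\cE_i\subset\cE_{i+1}$ elementary at $\infty$ and
$\cE_{i+n}=\cE_i(\infty)$, together with a trivialization along $I$. Let $w$ be
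the shift $(w\cE)_i=\cE_{i+1}$. We normalize the degree so that $\cD$ has degree
$0$ and $w$ raises the degree by one. Let $\cB^0$ be the part of degree $0$. For
$i\in\Z/n$, let $p_i$ be the $\PP^1$-bundle which forgets the members of the
chain with index $i$ modulo $n$.

Let $H$ classify triples $(\cE,\cE',t)$ with compatible inclusions
$\cE'_i\subset\cE_{i+1}$, elementary at $t\in C'$ and respecting the
trivializations. Put $a(\cE,\cE',t)=\cE$ and $b(\cE,\cE',t)=\cE'$. The maps
$(a,t)$ and $(b,t)$ from $H$ to $\cB\times C'$ are projective. Smooth-locally on
$\cB$, each is the product of $\cB$ with Drinfeld's local model, which is a
strictly semi-stable degeneration of $\PP^{n-1}$ at $\infty$; see
\cite[Ch.~3]{RZ2} and \cite{Spiess}. In particular $a$ and $b$ are smooth of
relative dimension $n$.

The fiber $Y$ of $H$ at $\infty$ is the union of the divisors
$Y_i=\{\cE_i=\cE_i'\}$, $i\in\Z/n$. For $J\neq\emptyset$, the intersection
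$Y_J=\bigcap_{i\in J}Y_i$ is smooth over $\cB$ under both $a$ and $b$, and
$Y_{\Z/n}$ is the diagonal $\Delta$. The \v Cech resolution exhibits $\one_Y$ as
an iterated extension of the $\one_{Y_J}[1-\#J]$. Its last term gives a map
$$
\alpha:\one_\Delta[1-n]\to\one_Y .
$$
For $\cH\in\DM(H)$, put
$$
\cH*M=(b,t)_!(\cH\otimes a^*M),\qquad \cH*^tM=(a,t)_!(\cH\otimes b^*M).
$$
We write $\sH M=\one*M$ and $\sH^tM=\one*^tM$.

\begin{lem}\label{lemStrata}
If $\emptyset\neq J\neq\Z/n$, then each of the functors $\one_{Y_J}*-$ and
$\one_{Y_J}*^t-$ is a smooth pull-back, followed by a proper push-forward,
followed by some $p_i^*$.
\end{lem}
\begin{proof}
Choose $i\notin J$ with $i+1\in J$. On $Y_J$ the condition
$\cE_i'\subset\cE_{i+1}$ is automatic. Hence $b:Y_J\to\cB$ is the base change
along $p_i$ of the correspondence in which $\cE'_i$ is forgotten. For the second
functor choose $i\notin J$ with $i-1\in J$, and forget $\cE_i$.
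\end{proof}

Let $\cX\to C'$ be the locus $b=\Frob\circ a$ in degree $0$. Its generic fiber
is $X_I$. Since $b$ is smooth on $H$ and on each $Y_J$, all of these are
transversal to the graph of Frobenius. So $\cX$ is strictly semi-stable at
$\infty$. Its stratum of dimension $0$ is $\cB^0(\F_q)$, and its strata of
dimension $1$ are the fibers of the $p_i$ over rational points. If $D$ is a
division algebra, then $\cX\to C'$ is proper; see \cite[\S6]{LRS} and
\cite[\S4.4]{BS}.

The set $\cB(\F_q)$ is the adelic double quotient for $D^\times$ with level $I$
and Iwahori level at $\infty$. We extend functions $f$ from $\cB^0(\F_q)$ to
$\cB(\F_q)$ by the rule $f\circ w=(-1)^{n-1}f$. Call $f$ \textit{harmonic} if
its sum over the rational points of every fiber of every $p_i$ is zero. For
$\Pi\in\cA(D)$, the space $\Pi^I$ consists of harmonic functions which obey this
rule and have finite support in $\cB^0(\F_q)$. The map $\alpha$, followed by
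specialization, gives
$$
\beta:H^0_c(\cB^0(\F_q))\to H^{n-1}_c(\cX_{\bar\infty})\to H_c^{n-1}(X_I).
$$

\begin{lem}\label{lemBeta}
The map $\beta$ commutes with the Hecke operators away from $\infty$. If $D$ is
a division algebra, then $\beta$ is injective on harmonic functions.
\end{lem}
\begin{proof}
The Hecke correspondences are finite \'etale over a neighborhood of $\infty$ and
preserve the labels $i$. One returns to degree $0$ by a power of $w$. Since $w$
permutes the labels cyclically, it multiplies $\alpha$ by $(-1)^{n-1}$. This
proves the first claim. In the proper case the weight spectral sequence
\cite{RZ1} degenerates at $E_2$, and $\beta$ is its edge map from $E_1^{n-1,0}$.
So $\ker\beta$ is spanned by the functions pulled back along the $p_i$. The
harmonic functions form the orthogonal complement of this subspace for a
positive definite rational form.
\end{proof}

The next theorem combines \cite[Thms.~14.9 and 14.12]{LRS} with the
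Jacquet--Langlands correspondence and strong multiplicity one \cite{BR}, and
with the Langlands correspondence \cite{Laf}.

\begin{thm}\label{thmLRS}
Let $D$ be a division algebra. For any level $I$, we have
$H^m(X_I)=\bigoplus_\Pi\Pi^I\otimes V^m_\Pi$ as a module for the Hecke algebra
and $G_F$. The non-zero Hecke modules $\Pi^I$ are irreducible and pairwise
non-isomorphic, and $\Pi$ runs through the following representations.
\begin{enumerate}
\item[(i)] The characters $\eta\circ\mathrm{Nr}$ with $\eta_\infty=1$. Here
$V_\Pi^m$ is a line for $m=0,2,\dots,2n-2$ and is zero otherwise, and $V_\Pi^0$
corresponds to $\eta$ by class field theory.
\item[(ii)] The elements of $\cA(D)$. Each has a transfer
$\mathrm{JL}(\Pi)\in\cA(M_n(F))$. Only $V_\Pi=V_\Pi^{n-1}$ is non-zero. It is
the irreducible $n$-dimensional representation attached to $\mathrm{JL}(\Pi)$,
in a normalization depending only on $n$. The inertia group at $\infty$ acts on
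it unipotently with a single Jordan block.
\end{enumerate}
\end{thm}

In case (ii), $V_\Pi$ stays irreducible on every open subgroup of $G_F$, because
the restriction is semisimple and its image contains a regular unipotent
element. The image of $\beta$ is fixed by the decomposition group at $\infty$,
so this group acts trivially on the line of inertia invariants of $V_\Pi$.

\subsection{Hecke functors}\label{ssHecke}
Let $\Sigma\subset C$ be a non-empty finite set and $C^\circ=C-\Sigma$. Let
$\cB$ be the stack above, with $\Sigma=I\cup\infty$, or a stack of vector
bundles of rank $n$ with a level structure along $\Sigma$. For vector bundles,
``elementary'' means of colength one. Let
$$
T^+,\ T^-:\DM(\cB)\to\DM(\cB\times C^\circ)
$$
be the functors of pull-back from $\cE$ and push-forward to $(\cE',t)$, along
the stack of inclusions $\cE\subset\cE'$, respectively $\cE'\subset\cE$, which
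are elementary at $t$. Their fibers at $x\in C^\circ$ are $T^\pm_x$. In
\S\ref{ssDES} they commute with $w$, and over $C^\circ$ we have $\sH=T^-w$ and
$\sH^t=w^{-1}T^+$.

The kernel of a composite of $d$ functors $T^\pm$ is a motive on the stack of
triples $(\cE,\cE',(t_1,\dots,t_d))$ with an isomorphism between $\cE$ and
$\cE'$ away from the $t_i$. It is the push-forward of $\one$ from the smooth
stack of sequences of $d$ modifications.

\begin{lem}\label{lemSym}
Where the $t_i$ are distinct, this kernel does not depend on the order of the
modifications. The resulting isomorphisms extend uniquely over $(C^\circ)^d$.
\end{lem}
\begin{proof}
The first claim is clear. The maps between the kernels for two orders form the
group $\Hom(\one\tw m,\omega_S)$, where $S$ is the fiber product of the two
stacks of sequences and $m$ is their dimension. Convolution maps are semi-small
\cite[\S4]{MV}, so the part of $S$ over the diagonals has dimension less than
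$m$. Removing it does not change this group, since motivic cohomology of smooth
schemes vanishes in negative twists.
\end{proof}

Thus the functors $T^\pm$ commute with each other, and $(T^\pm)^d$ is
equivariant for the symmetric group $S_d$. Decompose its fiber at $(x,\dots,x)$
as $\bigoplus_\lambda T^\pm_{\lambda,x}\otimes S_\lambda$, where $S_\lambda$
runs through the irreducible representations of $S_d$. By Springer theory
\cite{Laumon}, these can be indexed by partitions so that the kernel of
$T^+_{\lambda,x}$ realizes to the intersection complex attached to the
representation $V_\lambda$ of $\GL_n$, up to shift and twist. For
$T^-_{\lambda,x}$ one gets $V_\lambda^\vee$. For a finitely supported family of
partitions $\lambda=(\lambda_x)$, put $T^\pm_\lambda=\prod T^\pm_{\lambda_x,x}$.

On a product $\cB_1\times\cB_2$, a subscript indicates the factor on which a
functor acts. For a motive on $\cB\times S$, we write $\int_S$ for its
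$!$-push-forward to $\cB$.

\begin{defn}
The \textit{Rankin--Selberg functor} on $\DM(\cB_1\times\cB_2)$ is
$$
R_d\cK=\Big(\int_{(C^\circ)^d}(T_1^+)^d(T_2^+)^d\cK\Big)^{S_d},
$$
where the same points $t_1,\dots,t_d$ are used in both factors.
\end{defn}

\begin{lem}\label{lemCoeff}
Let $\Pi_j\in\cA(D_j)$ be isomorphic at all places of $C^\circ$. Let
$f=f_1\boxtimes f_2$ with $f_1\in\Pi_1^I$ and $f_2\in(\Pi_2^\vee)^I$. For a
rational point $z$ of $\cB_1\times\cB_2$,
$$
\sum_{z'}\frac{f(z')}{\#\mathrm{Aut}(z')}\,\tr(\Frob,(R_d\delta_z)_{z'})=c_df(z),
$$
where $c_d\neq0$ for infinitely many $d$.
\end{lem}
\begin{proof}
The $S_\lambda$ are self-dual. So the part of $R_d$ lying over an effective
divisor $E$ is the sum of the $T^+_\lambda\boxtimes T^+_\lambda$ with
$\sum|\lambda_x|x=E$. By \cite{Lusztig}, the trace function of the kernel of
$T^+_{\lambda,v}$ has Satake transform $q_v^{|\lambda|(n-1)/2}s_\lambda$, where
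$s_\lambda$ is the Schur polynomial in $n$ variables. The trace formula gives
the identity with
$$
c_d=q^{d(n-1)}\sum_{\sum|\lambda_v|\deg v=d}\ \prod_v
s_{\lambda_v}(\sigma_v)\,s_{\lambda_v}(\sigma_v^{-1}),
$$
where $\sigma_v$ is the Satake parameter. The central character of $\Pi_1$ has
finite order, so $\Pi_1$ is unitary under any identification of $\Ql$ with
$\mathbb C$. Hence $s_\lambda(\sigma_v^{-1})=\overline{s_\lambda(\sigma_v)}$,
and all terms are non-negative. If $d=mn\deg v$, the term with
$\lambda_v=(m,\dots,m)$ equals $1$.
\end{proof}


\section{Poincar\'e series}\label{SecPoinc}

\subsection{Saturated classes}
In this section and the next, $\Omega$ denotes a variable algebraically closed
field containing $\overline\F_q$. The symbols $F$, $\A$ and $\widehat\cO$ denote
the function field, the adeles and the integral adeles of $C_\Omega$. We assume
that $\Sigma$ contains the zeros and poles of a rational differential
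$\theta\neq0$. The component of an adele $g$ along $\Sigma$ is $g_\Sigma$.

For an effective divisor $N$ supported on $\Sigma$, let $K(N)$ be the principal
congruence subgroup of $\GL_n(\widehat\cO)$. A \textit{level} $K$ is the
preimage of a smooth subgroup of some $\GL_n(\cO_N)$. It defines a stack $\cB_K$
of vector bundles with level structure, with
$\cB_K(\Omega)=\GL_n(F)\backslash\GL_n(\A)/K$. The bundle attached to $g$ has
generic fiber $F^n$ and lattice $g\widehat\cO^n$. By Tsen's theorem and Morita
equivalence, the stack $\cB$ of \S\ref{ssDES} is of this form over
$\overline\F_q$, with $K_\infty$ an Iwahori subgroup. This identification
respects the functors $T^\pm$.

An \textit{object} on one of our stacks is a constructible motive on its base
change to some $\Omega$, supported in finitely many degrees. An open substack is
\textit{bounded} if it is quasi-compact in each degree.

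\begin{defn}
A class of objects on $\cB$ is \textit{saturated} if:
\begin{enumerate}
\item[(i)] it is stable under extension of $\Omega$, shifts, cones, direct
summands and tensor products with objects of $\DM(\Omega)$;
\item[(ii)] it contains $\int_S\cG$ whenever $S$ is a separated $\Omega$-scheme
of finite type and $\cG$ is an object on $\cB\times S$ whose fibers at all
geometric points of $S$ lie in the class.
\end{enumerate}
\end{defn}

A functor built from $*$-pull-backs, tensor products and $!$-push-forwards
commutes with fibers and with $\int_S$. Hence the preimage of a saturated class
under such a functor is saturated. We use this throughout.

\subsection{Fourier expansion}
Let $U\subset\GL_n$ be the upper triangular unipotent group. Let $U_j\subset U$
consist of the matrices whose off-diagonal entries vanish below the $j$th row,
so that $U_0=1$ and $U_{n-1}=U_n=U$. Let $Q_j$ be the unipotent radical of the
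standard parabolic subgroup of type $(j,n-j)$. Embed $\GL_{n-j}$ as the lower
right block, and put $P_j=U_j\rtimes\GL_{n-j}$. Then $P=P_1$ is the stabilizer
of the basis vector $e_1$, and $P_n=U$. Let
$$
\chi(u)=\mathrm{Res}\sum_iu_{i,i+1}\theta ,
$$
where $\mathrm{Res}$ is the sum of the residues at all points.

Let $V$ be $U_j$ or $Q_j$. Let $\phi(u)=\mathrm{Res}\,l(u)\theta$, where $l$ is
a homomorphism on $V$ given by an $F$-linear combination of matrix entries. For
an effective divisor $E\neq0$, let $V_E\subset V(\widehat\cO)$ be the congruence
subgroup. The quotient $V(F)\backslash V(\A)/V_E$ is an affine space, being an
iterated torsor under $H^1(\cO(-E))$. Take $E$ so large that
$V_E\subset gKg^{-1}$ and $\phi(V_E)=0$, and define
$$
[V,\phi,g]=\int_{u\in V(F)\backslash V(\A)/V_E}\cL(\phi(u))\otimes\delta_{ug}.
$$
Up to $\sim$, this does not depend on $E$. If $u_s$ is a family in $V(\A)$, then
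a change of variable gives an isomorphism of families
\begin{equation}\label{eqTransl}
[V,\phi,u_sg]\cong[V,\phi,g]\boxtimes\cL(-\phi(u_s)).
\end{equation}
The objects $[Q_j,0,g]$ with $0<j<n$ are called \textit{Eisenstein}.

For a column vector $\xi=(\xi_{j+1},\dots,\xi_n)$ over $F$, define a character
of $U_j(\A)$ by
$$
\chi^\xi(u)=\mathrm{Res}\Big(\sum_{i<j}u_{i,i+1}+\sum_{k>j}u_{jk}\xi_k\Big)\theta .
$$
The $j$th row maps $U_j(F)\backslash U_j(\A)/U_{j,E}$ onto
$H^1(\cO(-E))^{n-j}$, and the fiber over $0$ is the corresponding space for
$U_{j-1}$. Serre duality and orthogonality of characters give
\begin{equation}\label{eqFourier}
[U_{j-1},\chi,g]\sim\int_{\xi\in H^0(\cO(E+\dv\theta))^{n-j}}[U_j,\chi^\xi,g].
\end{equation}
If $\gamma\in\GL_{n-j}(F)$ and $\gamma\xi=e_{j+1}$, then conjugation by $\gamma$
gives
\begin{equation}\label{eqConj}
[U_j,\chi^\xi,g]\sim[U_j,\chi,\gamma g].
\end{equation}

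The \textit{height} of $g\in\GL_n(\A)$ is the least degree of an effective
divisor which bounds the poles of $g$ and $g^{-1}$.

\begin{lem}\label{lemFourier}
For each $g$ there is a number $h$ with the following property. The object
$\delta_g$ lies in the saturated class generated by the Eisenstein objects and
by the objects $[U,\chi,\gamma g]$, where $\gamma\in P(F)$ is defined over any
extension of $\Omega$ and $\gamma g$ has height at most $h$.
\end{lem}
\begin{proof}
We have $\delta_g=[U_0,\chi,g]$. Apply \eqref{eqFourier} for $j=1,\dots,n-1$ and
consider the geometric fibers. If $\xi=0$, then $\chi^\xi$ is trivial on
$Q_j(\A)$. Integrating over $Q_j$ first exhibits the fiber as an integral of
Eisenstein objects. If $\xi\neq0$, use \eqref{eqConj} and continue. We may take
for $\gamma^{-1}$ a matrix whose columns are $\xi$ and some standard basis
vectors. Its entries have bounded poles, so its determinant has boundedly many
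zeros. Since $\deg E$ can be bounded in terms of the height of $g$, so can the
height of $\gamma g$.
\end{proof}

\subsection{The Casselman--Shalika formula}
Let $\nu=(\nu_x)$ be a finitely supported family of elements of $\Z^n$, indexed
by $C^\circ(\Omega)$. Let $\varpi^{-\nu}$ be the diagonal adele with entries
$\varpi_x^{-\nu_{x,i}}$, where $\varpi_x$ is a uniformizer. For $g$ supported on
$\Sigma$, put $[\nu]=[U,\chi,g\varpi^{-\nu}]$. By the Iwasawa decomposition and
\eqref{eqTransl}, every object $[U,\chi,g']$ has this form, with $g=g'_\Sigma$.
Call $\nu$ \textit{dominant} if $\nu_{x,1}\leq\dots\leq\nu_{x,n}$ for all $x$.
If $\nu$ is not dominant, then $[\nu]=0$ by \eqref{eqTransl} and \eqref{eqAS}.
For dominant $\nu$, the vector $e_1$ lies in the lattice over $C^\circ$ if and
only if $\nu\geq0$. In that case we view $\nu$ as a family of partitions.

\begin{lem}\label{lemCS}
Let $\nu$ be dominant. The object $T^\pm_\lambda[\nu]$ is an iterated extension
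of objects $[\nu']\otimes M_{\nu'}$, one for each dominant $\nu'$. Here
$M_{\nu'}$ is a direct sum of twists $\one\tw r$. Its rank is the multiplicity
of $V_{\nu'}$ in $V_\nu\otimes V_\lambda$ for the sign $+$, and in
$V_\nu\otimes V_\lambda^\vee$ for the sign $-$. In particular,
$T^+_\nu[0]\sim[\nu]$ for $\nu\geq0$.
\end{lem}
\begin{proof}
We may treat one point $x$ at a time. Stratify the modifications of the lattice
$\varpi^{-\nu}\cO_x^n$ by the orbits $u\varpi^{-\nu'}\cO_x^n$, $u\in U(F_x)$. By
\eqref{eqTransl}, a stratum contributes $[\nu']\otimes M_{\nu'}$, where
$M_{\nu'}$ is the integral over it of the kernel of $T^\pm_{\lambda,x}$ tensored
with $\cL(-\chi(u))$. This is a direct summand of the same integral for a power
of $T_x^\pm$. The latter is taken over a space of sequences of lattices. Fixing
the orbit of each lattice cuts this space into affine spaces on which $\chi(u)$
is linear. Each contributes $0$ or some $\one\tw r$, and there are no extensions
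between such motives. So $M_{\nu'}$ is a sum of twists of $\one$. Its rank is
the dimension of its realization, which is the stated multiplicity by
\cite[Thm.~1]{FGV1}.
\end{proof}


\section{The Rankin--Selberg method}\label{SecRS}

\subsection{Statement}
An object $\cK$ on $\cB_{K_1}\times\cB_{K_2}$ is \textit{central} if
$T_1^-\cK\cong T_2^+\cK'$ over $C^\circ$ for some object $\cK'$. For example, if
$K_1=K_2$, then the part of $\Delta_!\one$ in any one degree is central.

\begin{defn}
A saturated class on $\cB_{K_1}\times\cB_{K_2}$ is \textit{admissible} if it
contains:
\begin{enumerate}
\item[(a)] all central objects;
\item[(b)] all objects $\cG\boxtimes\delta_z$ and $\delta_z\boxtimes\cG$ with
$\cG$ Eisenstein;
\item[(c)] all objects which vanish on some fixed bounded open substack.
\end{enumerate}
\end{defn}

\begin{thm}\label{thmRS}
Let $z$ be a point of $\cB_{K_1}\times\cB_{K_2}$. For all large $d$, the object
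$R_d\delta_z$ lies in every admissible class.
\end{thm}

\subsection{Bundles with a section}
Let $N$ be an effective divisor with support $\Sigma$ such that
$2N+\dv\theta>0$. Let $c$ be an idele supported on $\Sigma$ with divisor
$2N+\dv\theta$, and put $g_0=\mathrm{diag}(1,c,\dots,c^{n-1})$. On the vector
group $A=K(N)/K(2N)$ we have the linear form
$$
\chi_0(k)=\sum_{v\in\Sigma}\mathrm{Res}_v\sum_ik_{i,i+1}\,\theta/c .
$$
For $k\in U(\A)\cap K(N)$ it equals $\chi(g_0kg_0^{-1})$.

Let $\cY$ classify points $\cE$ of $\cB_{K(2N)}$ together with a section $s$
such that $s\equiv e_1$ modulo $N$ in the given trivialization. Its points are
the classes in $P(F)\backslash\GL_n(\A)/K(2N)$ of those $g$ for which
$g^{-1}e_1$ is integral and congruent to $e_1$ modulo $N$. Let $\cY_d$ be the
part where the degree exceeds that of $g_0$ by $d$. The objects $[U_j,\phi,g]$
and the functors $T^+$ and $R_d$ make sense on $\cY$, compatibly with
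push-forward to $\cB_{K(2N)}$. Formulas \eqref{eqTransl}--\eqref{eqConj} hold
there too, since they only involve elements of $P$.

The group $A$ acts on $\cY$ and on $\cB_{K(2N)}$. Put
$$
\epsilon\cG=\int_{k\in A}\cL(\chi_0(k))\otimes k_*\cG .
$$
Call $\cG$ \textit{equivariant} if the Gysin map
$\cG\tw{-\dim A}\to\epsilon\cG$ of the origin of $A$ is an isomorphism. This
property passes to cones. Every $\epsilon\cG$ is equivariant, and $\epsilon$
takes the Gysin map of any object to an isomorphism. The pull-back of an
equivariant $\cG$ under the action is $\cG\boxtimes\cL(\chi_0)$.

For dominant $\nu\geq0$, put $W_\nu=\epsilon[U,\chi,g_0\varpi^{-\nu}]$, and let
$W=W_0$. Define $\epsilon'$, $W'_\nu$ and $W'$ in the same way using $-\chi$ and
$-\chi_0$.

\begin{lem}\label{lemGen}
For $y\in\cY_d(\Omega)$, the object $\epsilon\delta_y$ lies in the saturated
class generated by the $W_\nu$ with $\nu$ of total degree $d$.
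\end{lem}
\begin{proof}
We repeat the proof of Lemma \ref{lemFourier} with $\epsilon$ applied to all
terms. A representative $g$ of $y$ satisfies
$g_\Sigma\in P_1(F_\Sigma)g_0K(N)$. It suffices to prove the following claim:
if $g_\Sigma\in P_j(F_\Sigma)g_0K(N)$, $\xi\in\{0,e_{j+1}\}$ and
$\epsilon[U_j,\chi^\xi,g]\neq0$, then $\xi=e_{j+1}$ and
$g_\Sigma\in P_{j+1}(F_\Sigma)g_0K(N)$.

We may assume $g_\Sigma=g_0m$ with $m\in\GL_{n-j}(F_\Sigma)$. Let $k\in K(N)$ be
the unipotent matrix supported on $\Sigma$ whose only non-zero off-diagonal
entries form the row $r=(k_{j,j+1},\dots,k_{j,n})$. Then
$$
\chi_0(k)=\mathrm{Res}\,(re_{j+1})\theta/c,\qquad
\chi^\xi(gkg^{-1})=\mathrm{Res}\,(rm^{-1}\xi)\theta/c .
$$
By equivariance, \eqref{eqTransl} and \eqref{eqAS}, these agree for all rows
$r\equiv0$ modulo $N$. The polar divisor of $\theta/c$ is $2N$, so
$m^{-1}\xi\equiv e_{j+1}$ modulo $N$. Hence $\xi=e_{j+1}$, and $mk'$ fixes
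$e_{j+1}$ for some $k'\in K(N)\cap\GL_{n-j}(F_\Sigma)$. Then $mk'\in P_{j+1}$,
which proves the claim.
\end{proof}

Let $\epsilon_d$ be the object on $\cY_d\times\cY_d$ obtained by applying
$\epsilon$ to the first variable of $\Delta_!\one$. It is the kernel of the
functor $\epsilon$ on $\cY_d$.

\begin{lem}\label{lemZero}
Let $O\subset\cY_0$ be the $A$-orbit of $g_0$. Then $W$ vanishes outside $O$,
its stalks on $O$ are twists of $\one$, and $\epsilon_0\sim W\boxtimes W'$.
\end{lem}
\begin{proof}
The bundle attached to $g_0$ is a sum of line bundles of strictly decreasing
degrees. So its automorphisms which are trivial along $N$ form the unipotent
group $\Gamma=U(F)\cap g_0K(N)g_0^{-1}$, an affine space, and $O$ is the locally
closed substack $[\Gamma\backslash A]$. By the residue theorem $\chi_0$ vanishes
on the image of $\Gamma$, so it descends to $O$. Hence
$\epsilon\delta_{g_0}\sim\cL(\chi_0)$, extended by zero from $O$.

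For $r\geq1$ we have $H^1(\cO(r(2N+\dv\theta)-N))=0$. Therefore
$$
U(\A)=U(F)\cdot\big(U(\A)\cap g_0K(N)g_0^{-1}\big).
$$
Up to twist, the integral defining $W$ can be taken over the second factor,
where its integrand is constant. So $W\sim\epsilon\delta_{g_0}$.

By Lemma \ref{lemGen}, $\epsilon\delta_y$ vanishes outside $O$ for all
$y\in\cY_0$. It also vanishes outside the orbit of $y$, so it is zero unless
$y\in O$. Thus $\epsilon_0$ is the push-forward of $\cL(\chi_0)$ along
$A\times O\to O\times O$. This map is a fibration with fiber $\Gamma$, so
$\epsilon_0\sim\cL(\chi_0)\boxtimes\cL(-\chi_0)$.
\end{proof}

Let $\cM$ classify a point $(\cE',s)$ of $\cY$, a point $t\in C^\circ$, and a
subsheaf $\cE\subset\cE'$ which is elementary at $t$ and contains $s$. Let
$\pi:\cM\to\cY$ record $(\cE',s)$. Let $\rho:\cM\to\cY\times C^\circ$ record
$(\cE,s,t)$; it is a $\PP^{n-1}$-bundle. Put
$$
\sF=\rho_!\pi^*,\qquad \sE=\pi_!\rho^! .
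$$
The right adjoint of $\sF$ is $\pi_*\rho^!$. We allow an arbitrary stack of
parameters as an additional factor, and omit it from the notation.

\begin{lem}\label{lemClean}
If $\cG$ is an equivariant object on $\cY\times C^\circ$, then
$\sE\cG\to\pi_*\rho^!\cG$ is an isomorphism.
\end{lem}
\begin{proof}
Letting $t$ run over all of $C$, we get an open immersion $j:\cM\to\overline\cM$
with $\overline\cM$ proper over $\cY$. The group $A$ acts on $\overline\cM$, and
$\cG'=j_*\rho^!\cG$ transforms under it by $\cL(\chi_0)$. It suffices to show
that $\cG'$ vanishes at each geometric point $m$ with $t=v\in\Sigma$.

At $m$, the image of $\cE$ in the fiber $\cE'_v=\Omega^n$ is the kernel of a
linear form $\varphi\neq0$. Since $s$ lies in $\cE$, we have $\varphi(e_1)=0$.
Choose $i$ with $\varphi(e_i)=0$ and $\varphi(e_{i+1})\neq0$. Let $C_v$ be an
affine neighborhood of $v$ which meets $\Sigma$ only in $v$. Let $\Gamma_t$ be
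the graph of a variable point $t\in C_v$. Choose a section $\zeta$ of
$\cO(\Gamma_t-2N)$ on $C_v\times C_v$ which generates it at $(v,v)$.

Let $\widetilde\cM$ classify points of $\overline\cM$ with $t\in C_v$, together
with a basis $b_1,\dots,b_n$ of $\cE'$ on the completion along $v\cup\Gamma_t$
such that $\cE$ is spanned there by $b_1,\dots,b_{n-1}$ and $\cO(-\Gamma_t)b_n$.
Lift $m$ to a point $\tilde m$ with $b_1(v)=e_i$ and $\varphi(b_n(v))=1$.

We let $x\in\mathbb G_a$ act on $\widetilde\cM$ as follows. Keep $(\cE,s,t)$ and
$b_1,\dots,b_{n-1}$, and replace $b_n$ by $b_n+x\zeta b_1$. The new $\cE'$ is
spanned near $v\cup\Gamma_t$ by the new basis. Its trivialization at $v$ has the
same matrix in the new basis as the old one had in the old basis. The last
coordinate of $s$ vanishes on $\Gamma_t$, so the coordinates of $s$ do not
change modulo $2N$, and the action is well defined. For $t\neq v$ the basis does
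not change modulo $2N$, so $\rho$ is invariant.

The action and the projection give two formally smooth maps
$\mathbb G_a\times\widetilde\cM\to\overline\cM$ over $C$. They depend on the
basis only to a finite order, and so come from smooth maps. By smooth base
change, $\cG'$ is constant along the orbit of $\tilde m$. On the other hand, for
$t=v$ the function $\zeta$ generates $\cO(v-2N)$ at $v$. So this orbit maps to
the orbit of $m$ under the one-parameter subgroup $1+x\zeta\,e_i\otimes\varphi$
of $A$. On this subgroup $\chi_0$ equals
$x\,\varphi(e_{i+1})\,\mathrm{Res}_v(\zeta\theta/c)$, which is a non-zero linear
form. Now \eqref{eqAS} gives $\cG'_m=0$.
\end{proof}

\begin{prop}\label{propRS}
On $\cY_d\times\cY_d$ we have $R_d(W\boxtimes W')\sim\epsilon_d$.
\end{prop}
\begin{proof}
First we show that an equivariant object $\cG$ on $\cY_d$ with $\sF^d\cG=0$ is
zero. Put $(\cG,\cG')=R\Gamma_c(\cY,\cG\otimes\cG')$. For this pairing the fiber
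of $\sF$ at $x$ is the transpose of $T_x^+$. Since $W'_\nu\sim T_\nu^+W'$, we
get $(\cG,W'_\nu)=0$ for all $\nu$ of degree $d$. By Lemma \ref{lemGen},
$$
\cG_y\sim(\epsilon\cG,\delta_y)=(\cG,\epsilon'\delta_y)=0
\quad\text{for all $y$.}
$$

Next we construct a map. By Lemma \ref{lemClean}, applied $d$ times, $\sE^d$
agrees on equivariant objects with the right adjoint of $\sF^d$. The
$S_d$-structure of $\sF^d$ induces one on its adjoint. This is the structure
given by Lemma \ref{lemSym}, since both come from isomorphisms of kernels which
agree away from the diagonals. The unit of the adjunction is invariant, so it
gives a map
$$
\iota:\epsilon_d\to(\sE^d\sF^d\epsilon_d)^{S_d},
$$
where the functors act on the first variable. By the triangle identity,
$\sF^d(\iota)$ is a split monomorphism. Applying $\sF^d$ to the first variable
of $\epsilon_d$ is the same as applying $(T^+)^d$ to the second variable of
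$\epsilon_0$. So by Lemma \ref{lemZero} the target of $\iota$ is a twist of
$R_d(W\boxtimes W')$.

It remains to show that the cone $\cC$ of $\iota$ vanishes. The functor $\sF$ is
obtained from $T^-$ by discarding the modifications in which $s$ acquires a
pole. In Lemma \ref{lemCS} this discards the terms where $\nu'$ has a negative
entry. The only $\nu'\geq0$ of degree $0$ is $0$. Hence, for $\lambda$ and $\nu$
of degree $d$, the $\lambda$-part of $\sF^dW_\nu$ is a twist of $W$ if
$\lambda=\nu$, and is zero otherwise. So $\sF^dW_\nu$ is supported over finitely
many points of $(C^\circ)^d$, its stalks are sums of twists of $\one$, and
$$
(\sE^d\sF^dW_\nu)^{S_d}\sim T_\nu^+W\sim W_\nu .
$$

View $\iota$ as a map of kernels, and apply it to $W_\nu$ in the second
variable. We get a map between two twists of $W_\nu$, with equivariant cone
$\cC(W_\nu)$. After applying $\sF^d$, this map is on each stalk a split
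monomorphism between sums of twists of $\one$ of equal rank. So it is an
isomorphism, and the first step gives $\cC(W_\nu)=0$. By Lemma \ref{lemGen},
$\cC(\epsilon\delta_y)=0$ for all $y$. The functors defined by both kernels
factor through $\epsilon$, so $\cC(\delta_y)\sim\cC(\epsilon\delta_y)=0$. Thus
$\cC=0$.
\end{proof}

From now on we also write $W$ and $W'$ for their push-forwards to $\cB_{K(2N)}$.

\begin{cor}\label{corRS}
There is a number $d_0$, depending only on $C$, $n$ and $\deg N$, such that for
$d\geq d_0$ every admissible class on $\cB_{K(2N)}\times\cB_{K(2N)}$ contains
$R_d(W\boxtimes W')$.
\end{cor}
\begin{proof}
By Proposition \ref{propRS}, this object is a twist of $\epsilon\Delta_!\cG_d$,
where $\cG_d$ is the push-forward of $\one$ from $\cY_d$. In the relevant
degree, let $S$ be the closed locus where $H^1(\cE(-N))\neq0$. Outside $S$ the
stack $\cY_d$ is an affine bundle, so $\cG_d$ is a twist of $\one$ there. The
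object $\epsilon\Delta_!\one$ is central. So it suffices to treat
$\epsilon\Delta_!\cG$ with $\cG$ supported on $S$.

By (c), we may assume that $\cG$ is extended by zero from a quasi-compact open
substack. Its preimage $B'$ in $\cB_{K(N')}$ is a scheme for large $N'$, and is
a torsor over it under a split unipotent group. So
$\cG\sim\int_{z\in B'}\delta_z\otimes\cG_z$. By (b), it now suffices to show
that $\delta_z$ is a twist of an Eisenstein object for $z\in S$.

The least Harder--Narasimhan slope of $\cE\in S$ is at most
$\deg(N+\dv\theta)$, while its mean slope grows with $d$. For large $d$, two
consecutive slopes differ by more than $\deg(2N+\dv\theta)$. The corresponding
subbundle $\cE_1$, of rank $j$, satisfies
$H^1(\cHom(\cE/\cE_1,\cE_1)(-2N))=0$ by Serre duality. Choose a representative
$g$ of $z$ adapted to $\cE_1$. Then
$Q_j(\A)=Q_j(F)\cdot(Q_j(\A)\cap gK(2N)g^{-1})$, and so
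$[Q_j,0,g]\sim\delta_z$.
\end{proof}

\subsection{Proof of Theorem \ref{thmRS}}
Represent $z$ by a pair of adeles whose lattices contain $e_1$ over $C^\circ$.
Apply Lemma \ref{lemFourier} to both factors, with $\chi$ in the first and
$-\chi$ in the second. A Hecke functor takes $[Q_j,0,g]$ to an integral of
objects $[Q_j,0,gg']$. So $R_d$ takes the terms with an Eisenstein factor into
every admissible class. It remains to treat
$$
R_d\big([U,\chi,g_1\varpi^{-\nu_1}]\boxtimes[U,-\chi,g_2\varpi^{-\nu_2}]\big),
$$
where $\nu_1,\nu_2\geq0$ are dominant, and $g_1,g_2$ are supported on $\Sigma$
and have bounded height. By the height bound, we can fix one $N$ as above such
that $g_j^{-1}K(N)g_j\subset K_j$ for all $g_j$ which occur.

Let $\Xi_j$ be pull-back from $\cB_{K(2N)}$ to a sufficiently deep level $K(N')$
followed by push-forward to $\cB_{K_j}$ along $g\mapsto gg_0^{-1}g_j$. Then
$$
\Xi_1W\sim\int_{k\in K(N)/K(N')}\cL(\chi_0(k))\otimes[U,\chi,g_0kg_0^{-1}g_1].
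$$
Write $k=k^+k^-$ with $k^+\in U(\A)\cap K(N)$ and $k^-\in K(N)$ lower
triangular. Since $c$ is integral, $g_0k^-g_0^{-1}\in K(N)$, so this factor is
absorbed by $K_1$. Also $\chi_0(k)=\chi(g_0k^+g_0^{-1})$. By \eqref{eqTransl}
the integrand is constant, and $\Xi_1W\sim[U,\chi,g_1]$. Similarly
$\Xi_2W'\sim[U,-\chi,g_2]$.

The functor $R_d$ commutes with the $\Xi_j$, and with the $T^+_x$ by Lemma
\ref{lemSym}. So by Lemma \ref{lemCS} our object is, up to twist, a direct
summand of $\Phi R_d(W\boxtimes W')$, where $\Phi$ is a composite of
$\Xi_1\boxtimes\Xi_2$ and of functors $T_x^+$ on either factor.

Let $\cI$ be an admissible class. The functor $\Phi$ commutes with $T_1^-$ and
$T_2^+$, so it preserves central objects. It takes objects of type (b) to
integrals of such objects. It is given by a correspondence whose projections are
of finite type, so the restriction of $\Phi\cK$ to a bounded open substack
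depends only on the restriction of $\cK$ to another one. Hence $\Phi^{-1}\cI$ is
admissible over the field of definition of $\Phi$. Corollary \ref{corRS} applies
for all $d\geq d_0$, and $d_0$ is the same for all terms. \qed


\section{Reduction at $\infty$}\label{SecInfty}

We return to $\F_q$ and to the stacks $\cB_1,\cB_2$ attached in \S\ref{ssDES} to
$D_1,D_2$ and a common level $I$. Assume that $D_2$ is a division algebra, and
that $I\cup\infty$ contains the zeros and poles of a rational differential. We
fix quasi-compact open substacks
$$
B_j^-\subset B_j\subset B_j^+\subset\cB_j^0\qquad(j=1,2)
$$
with the following properties.
\begin{itemize}
\item $B_1^-$ contains the image of the generic fiber of $\cX_1$, and $B_2^-$
contains the image of $\cX_2$.
\item $B_j$ contains all points joined to $B_j^-$ by the correspondence $H_j$ in
either direction. The same holds for $B_j^+$ and $B_j$.
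\item $B_j^+$ and the images $p_i(B_j^+)$ are quasi-projective schemes.
\end{itemize}
The first two properties are preserved when we enlarge $I$ and take preimages.
The third then holds for large $I$, as in \cite[\S\S4--5]{LRS}.

Put $B=B_1\times B_2$, and define $B^\pm$ similarly. The functors $\sH_1$ and
$\sH_2^t$ take $\DM(B^+)$ to $\DM(B\times C')$, and $\DM(B)$ to
$\DM(B^-\times C')$. They are weight-exact. By a \textit{projection} we mean one
of the $2n$ maps $p_i$ on the two factors.

\subsection{Removing the Eisenstein series}
Let $\cJ\subset\DM(B\times C^\circ)$ be the thick subcategory generated by the
objects $\sH_2^tL$ with $L\in\DM(B^+)$, and by the objects $p^*Q$, where $p$ is
a projection and $Q\in\DM(p(B)\times C^\circ)$.

\begin{prop}\label{propThick}
Let $z\in B(\F_q)$, and let $\cK_d$ be the restriction of
$w_1^{-d}w_2^{-d}R_d\delta_z$ to $B^+$. Then $\sH_1\cK_d\in\cJ$ for all large
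$d$.
\end{prop}
\begin{proof}
For a scheme $S$, define $\cJ_S\subset\DM(B\times C^\circ\times S)$ in the same
way, with $L$ and $Q$ allowed to vary over $S$. These categories are stable
under pull-back and $!$-push-forward in $S$, and under tensor product with
$\DM(S)$.

An object $\cG$ lies in $\cJ_S$ if all its geometric fibers over $S$ lie in the
corresponding categories. Indeed, we may assume that $S$ is reduced. By
continuity, the pull-back of $\cG$ lies in $\cJ_{S'}$ for some finite cover $S'$
of a non-empty open subscheme of $S$. After shrinking, this cover is a composite
of an \'etale and a radicial one. The restriction of $\cG$ to the open subscheme
is then a direct summand of the push-forward from $S'$. We conclude by
localization and noetherian induction.

Let $\cI$ be the class of objects $\cK$ on $(\cB_1\times\cB_2)_\Omega$ such that
the restriction of $\sH_1w_1^rw_2^{r'}\cK$ lies in $\cJ_\Omega$ for all
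$r,r'\in\Z$. By the previous paragraph it is saturated. It contains the central
objects, because $\sH=T^-w$ and $\sH^t=w^{-1}T^+$. It contains the objects which
vanish on all translates $w_1^rw_2^{r'}B^+$. It also contains all pull-backs
along projections, since $T^-$ commutes with these and $w$ permutes them.

We check that $\cI$ contains $[Q_j,0,g]\boxtimes\delta_{z'}$; the other factor
is treated in the same way. Let $\cE$ be the chain of vector bundles attached to
$g$. Let $\cE^{\mathrm{sub}}_i\subset\cE_i$ be the subbundle generically spanned
by $e_1,\dots,e_j$. Since $0<j<n$, there is an $i$ with
$$
\cE^{\mathrm{sub}}_{i-1}=\cE^{\mathrm{sub}}_i\neq\cE^{\mathrm{sub}}_{i+1}.
$$
The fiber of $p_i$ through $g$ is the projective line of $\cE_{i+1}/\cE_{i-1}$.
Let $g'$ be its point given by the image of $\cE^{\mathrm{sub}}_{i+1}$. In a
basis adapted to both the chain and the subbundle, the complement of $g'$ is the
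orbit of $g$ under a one-parameter root subgroup of $Q_j(F_\infty)$. By
\eqref{eqTransl} there is a triangle
$$
[Q_j,0,g]\tw{-1}\to p_i^*p_{i!}[Q_j,0,g]\to[Q_j,0,g'] .
$$
So we may replace $g$ by $g'$. This preserves $\deg\cE_0$ and increases
$\sum_{i=0}^{n-1}\deg\cE_i^{\mathrm{sub}}$ by one. These degrees are the same at
all points $ug$ with $u\in Q_j(\A)$. After finitely many steps the object
vanishes on any given bounded open substack, so it lies in $\cI$.

Thus $\cI$ is admissible. Theorem \ref{thmRS} gives the assertion over
$\overline\F_q$. The second paragraph, with $S=\mathrm{Spec}\,\F_q$, gives it
over $\F_q$.
\end{proof}

\subsection{The lowest weight}
Let $S$ be a point, $C^\circ$ or $C'$. Let $\cP$ be the category of direct
summands of finite sums of objects $p^*Q$ on $B\times S$, where $p$ is a
projection and $Q$ is pure. For maps between pure objects, write $u\equiv u'$ if
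$u-u'$ factors through an object of $\cP$. Let $\bar{\mathsf t}$ be the weight
complex functor followed by passage to the quotient by this relation. It kills
the thick subcategory generated by $\cP$, which contains all pull-backs along
projections. Let $i$ and $j$ be the inclusions of $B\times\infty$ and
$B\times C^\circ$ in $B\times C'$.

\begin{lem}\label{lemLambda}
Let $\sG,\sG'\in\{\sH_1,\sH_2^t\}$, and let $M,M'$ be pure on $B^+$.
\begin{enumerate}
\item[(i)] For each map $u:\sG M\to\sG'M'$ on $B\times C'$ there is a map
$\Lambda(u):M\to M'$ on $B$ with
$$
i^*u\circ\alpha=\alpha\circ\Lambda(u)[1-n].
$$
It is unique up to $\equiv$, and $u\equiv0$ implies $\Lambda(u)\equiv0$.
\item[(ii)] Every map $j^*\sG M\to j^*\sG'M'$ is of the form $j^*u$. If
$j^*u\equiv0$, then $u\equiv0$.
\end{enumerate}
The same holds with $(B^-,B)$ in place of $(B,B^+)$.
\end{lem}
\begin{proof}
(i) By Lemma \ref{lemStrata}, the cone of $\alpha:M[1-n]\to i^*\sG M$ is an
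iterated extension of objects $P_J[1-\#J]$ with $P_J\in\cP$ and $0<\#J<n$. So it
has weights $\geq2-n$. The same holds for $\sG'M'$. Since $M[1-n]$ has weight
$1-n$, the map $i^*u\circ\alpha$ lifts through $\alpha$. Moreover
$\bar{\mathsf t}(\alpha)$ is an isomorphism, so the class of $\Lambda(u)$ is
determined by $\bar{\mathsf t}(i^*u)$. The latter is zero if $u\equiv0$.

(ii) Let $L,L'$ be pure on $B\times C'$. There is an exact sequence
$$
\Hom(i^*L,i^!L')\to\Hom(L,L')\to\Hom(j^*L,j^*L')\to\Hom(i^*L,i^!L'[1]).
$$
The last group vanishes by weights. This proves the first claim.

A pure object $Q$ over $C^\circ$ is a direct summand of the restriction of a
pure object over $C'$, because $j_!Q\to j_*Q$ factors through the weight zero
truncation of $j_!Q$. So if $j^*u\equiv0$, then $j^*u$ factors through the
restriction of an object of $\cP$. Extending both factors and subtracting, we
may assume $j^*u=0$. Then $u$ comes from a map $i^*\sG M\to i^!\sG'M'$, whose
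target has weights $\geq0$. The fiber of $i^*\sG M\to\bigoplus_{\#J=1}P_J$ has
weights $\leq-1$. Hence $u$ factors through $i_*\bigoplus_{\#J=1}P_J$, which
lies in $\cP$.
\end{proof}

By uniqueness, $\Lambda$ respects sums and composition up to $\equiv$, and
$\Lambda(\sG v)\equiv v$.

\begin{prop}\label{propPure}
Let $\cK\in\DM(B^+)$ satisfy $j^*\sH_1\cK\in\cJ$, and let
$(M^\bullet,\partial)$ be a weight complex of $\cK$. There are maps
$u^k:\sH_1M^k\to\sH_2^tM^k$ on $B^-\times C'$ and $h^k:M^k\to M^{k-1}$ on $B^-$
such that
$$
\Lambda(u^k)\equiv1+\partial h^k+h^{k+1}\partial .
$$
\end{prop}
\begin{proof}
Apply $\bar{\mathsf t}$ on $B\times C^\circ$. The complex $\sH_1M^\bullet$ lies
in the thick subcategory generated by the objects $\sH_2^tL$ with $L$ pure. So,
modulo $\cP$, it is a homotopy retract of a bounded complex with terms
$\sH_2^tL^k$. This gives maps $\phi^k:\sH_1M^k\to\sH_2^tL^k$, maps $\psi^k$ in
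the opposite direction, and maps $s^k:\sH_1M^k\to\sH_1M^{k-1}$, such that
$$
\psi^k\phi^k\equiv1+(\sH_1\partial)s^k+s^{k+1}(\sH_1\partial).
$$
By Lemma \ref{lemLambda}(ii), these maps extend over $C'$ and the relation still
holds there. Put $h^k=\Lambda(s^k)$ and
$u^k=\sH_2^t(\Lambda(\psi^k))\circ\phi^k$. Then
$\Lambda(u^k)\equiv\Lambda(\psi^k\phi^k)$, and the claim follows by applying
$\Lambda$ to the relation.
\end{proof}

\subsection{Traces}
For an endomorphism $v$ of a motive $M$ on $B^-$, put
$$
\kappa_v(z)=\tr(v\circ\Frob,M_z),\qquad z\in B^-(\F_q).
$$
This kernel takes a function $f_1$ on $B_1^-(\F_q)$ to the function
$\kappa_vf_1=\sum_{z_1}f_1(z_1)\kappa_v(z_1,\cdot)$ on $B_2^-(\F_q)$.

\begin{prop}\label{propTrace}
Let $M$ be pure on $B$, and let $u:\sH_1M\to\sH_2^tM$ be a map on
$B^-\times C'$. There is a cycle $Z$ of dimension $n-1$ on the product of the
generic fibers of $\cX_1$ and $\cX_2$ such that
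$$
Z_*\beta(f_1)=\beta(\kappa_{\Lambda(u)}f_1)
$$
for all functions $f_1$ on $B_1^-(\F_q)$.
\end{prop}
\begin{proof}
Replace $H_1$ by $b^{-1}(B_1^-)$ and $H_2$ by $a^{-1}(B_2^-)$. This replaces
$\cX_1$ by an open subscheme with the same generic fiber, and does not change
$\cX_2$. Let $\iota_j:\cX_j\to H_j$ and $\pi_j:\cX_j\to C'$ be the natural maps.
Put $H=H_1\times_{C'}H_2$, and let $\iota:\cX_1\times_{C'}\cX_2\to H$ be the
inclusion. Let $c=(c_1,c_2):H\to B\times B$, where $c_1=(a,a)$ and $c_2=(b,b)$.

Let $\Gamma=(\mathrm{id},\Frob):B\to B\times B$. The isomorphism
$\Frob^*M\cong M$ and evaluation give a map
$\DD M\boxtimes M\to\Gamma_*\omega_B$. Applying $c^!$, we get
\begin{equation}\label{eqTrace}
\Theta:=\cHom(c_1^*M,c_2^!M)=c^!(\DD M\boxtimes M)
\longrightarrow\iota_*\omega_{\cX_1\times_{C'}\cX_2}.
\end{equation}

Let $\cH_j$ lie in the thick subcategory of $\DM(H_j)$ generated by $\one$ and
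the $\one_{Y_J}$. Put $\cH_2^\vee=\cHom(\cH_2,b^!\one)$. There are natural
isomorphisms
$$
\cH_2\otimes b^*M\cong\cHom(\cH_2^\vee,b^!M),\qquad
\iota_2^*\cH_2\cong\iota_2^!\cH_2\tw{\dim B_2}=\DD\,\iota_2^*\cH_2^\vee .
$$
It suffices to check these on the generators. The first holds because $H_2$ and
the $Y_J$ are smooth under $b$. The second is the Gysin map, and holds because
they are transversal to the graph of Frobenius. The first isomorphism,
adjunction and base change give
$$
\Hom(\cH_1*M,\ \cH_2*^tM)=\Hom(\cH_1\boxtimes_{C'}\cH_2^\vee,\ \Theta).
$$
Composing with \eqref{eqTrace} and using the second isomorphism, we obtain a map
$$
\Tr:\Hom(\cH_1*M,\ \cH_2*^tM)\to
\Hom(\pi_{1!}\iota_1^*\cH_1,\ \pi_{2*}\iota_2^*\cH_2),
$$
which is natural in $\cH_1$ and $\cH_2$.

Take $\cH_1=\cH_2=\one$. Then $\cH_2^\vee=\one\tw n$, so $u$ and \eqref{eqTrace}
give an element of $\CH_n(\cX_1\times_{C'}\cX_2)$, and $\Tr(u)$ is the action of
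this cycle. Let $Z$ be its generic fiber.

Take $\cH_j=\one_Y$. By naturality for the maps $\one\to\one_Y$, and since
$\pi_2$ is proper, $\Tr(i^*u)$ is the fiber of $\Tr(u)$ at $\infty$. So the
specialization maps intertwine $\Tr(i^*u)$ with $Z_*$.

Take $\cH_j=\one_\Delta[1-n]$. By naturality for $\alpha$ and Lemma
\ref{lemLambda}(i), the maps $\alpha$ intertwine $\Tr(\Lambda(u))$ with
$\Tr(i^*u)$. By construction, $\Tr(\Lambda(u))$ is given by the function on
$B^-(\F_q)$ whose values are the local terms of the Lefschetz--Verdier pairing
of $\Lambda(u)$ with the Frobenius correspondence $\Frob^*M\to M$. These are the
local terms of the composite correspondence \cite[Exp.~III]{SGA5}. Frobenius is
contracting near rational points, so they equal the traces on stalks
\cite[Thm.~2.1.3]{Var}. Thus this function is $\kappa_{\Lambda(u)}$.
\end{proof}


\section{Jacquet--Langlands cycles}\label{SecJL}

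\begin{proof}[Proof of Theorem \ref{thmMain}]
Choose non-zero $f_1\in\Pi_1^{I_1}$ and $f_2\in(\Pi_2^\vee)^{I_2}$, and put
$f=f_1\boxtimes f_2$. Choose a level $I\geq I_1,I_2$ and open substacks as in
Section \ref{SecInfty}. We arrange that $\Pi_1$ and $\Pi_2$ are isomorphic at
all places of $C^\circ$. Since $f$ has finite support in degree $0$, we can also
arrange that $B^-$ contains every fiber of a projection which meets this
support. Choose $z\in B^-(\F_q)$ with $f(z)\neq0$.

For an endomorphism $v$ of a motive on $B^-$, put
$$
\tau(v)=\sum_{z'\in B^-(\F_q)}f(z')\kappa_v(z').
$$
Maps of motives commute with Frobenius, so $\tau(vv')=\tau(v'v)$. Suppose $v$ is
an endomorphism of $p^*Q$. On a fiber $\PP^1$ of $p$ the cohomology sheaves of
the realization of $p^*Q$ are geometrically constant, so $\kappa_v$ is constant
on the rational points of this fiber. Since $f_1$ and $f_2$ are harmonic,
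$\tau(v)=0$. It follows that $v\equiv0$ implies $\tau(v)=0$.

Choose $d$ so that Proposition \ref{propThick} applies and $c_d\neq0$. Apply
Proposition \ref{propPure} to $\cK_d$. In the alternating sum the terms
involving the $h^k$ cancel. Using Lemma \ref{lemCoeff}, we get
$$
\sum_k(-1)^k\tau(\Lambda(u^k))=\sum_k(-1)^k\tau(1_{M^k})
=\tau(1_{\cK_d})=c_df(z)\neq0 .
$$
Put $\kappa=\sum(-1)^k\kappa_{\Lambda(u^k)}$. We have shown that $\kappa f_1$
pairs non-trivially with $f_2$. So its projection to $\Pi_2^{I_2}$ is non-zero.
By strong multiplicity one, this projection is given by a Hecke operator $T$,
which we may choose to act as the corresponding projector on cohomology too.

Let $Z^k$ be the cycle attached to $u^k$ by Proposition \ref{propTrace}, and put
$Z=T\circ\sum(-1)^kZ^k$. By Lemma \ref{lemBeta},
$$
Z_*\beta(f_1)=\beta(T\kappa f_1)\neq0,
$$
and $\beta(f_1)$ is the pull-back of a class in $H_c^{n-1}(X_1)[\Pi_1]$. The
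push-forward of $Z$ to the levels $(I_1,I_2)$ is the required cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmDr}]
Only finitely many $\Pi\in\cA(D)$ have $\Pi^I\neq0$. For these, put
$\Pi'=\mathrm{JL}(\Pi)$, and choose $I'$ so that
$\dim(\Pi')^{I'}\geq\dim\Pi^I$. Write
$H_c^{n-1}(X^{\mathrm{Dr}}_{I'})[\Pi']=(\Pi')^{I'}\otimes V'_\Pi$. Theorem
\ref{thmMain} gives an algebraic non-zero element of
$$
\Hom((\Pi')^{I'},\Pi^I)\otimes\Hom_{G_F}(V'_\Pi,V_\Pi).
$$
By the density theorem, the Hecke algebras map onto
$\prod_\Pi\End((\Pi')^{I'})$ and $\prod_\Pi\End(\Pi^I)$. Composing with Hecke
correspondences and adding, we get a cycle which acts on the sum of these spaces
as $\bigoplus a_\Pi\otimes\varphi_\Pi$, with $a_\Pi$ surjective and
$\varphi_\Pi\neq0$. Each $\varphi_\Pi$ is surjective because $V_\Pi$ is
irreducible. Surjectivity onto $H_{\mathrm{cusp}}(X_I)$ is a Zariski open
condition on the coefficients of the cycle, so these can be chosen in $\Q$.
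\end{proof}

For $n=2$, a cycle with rational coefficients on a product of curves has a
multiple which defines a homomorphism of Jacobians. So Theorem \ref{thmDr} gives
a surjection from a Drinfeld modular Jacobian onto the Jacobian of $X_I$, with
no appeal to the isogeny theorem.

\begin{proof}[Proof of Theorem \ref{thmTate}]
Let $L/F$ be a finite Galois extension. It suffices to show that every class
fixed by $G_L$ is algebraic over $\bar F$. One then descends to any field over
which the class is defined by averaging the cycle.

Write $H^*(X_j)=H_{\mathrm{alg}}\oplus H_{\mathrm{cusp}}$ according to the two
cases of Theorem \ref{thmLRS}. The powers of a hyperplane class on the geometric
components of $X_j$ span a subspace on which an open subgroup of $G_F$ acts
through characters. So this subspace lies in $H_{\mathrm{alg}}$, and it is all
of $H_{\mathrm{alg}}$ by a count of dimensions. Thus
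$H_{\mathrm{alg}}\otimes H_{\mathrm{alg}}$ is algebraic. The $V_\Pi$ are
irreducible of dimension at least $2$ under $G_L$. Hence the mixed terms contain
no Tate classes, and neither does $H_{\mathrm{cusp}}\otimes H_{\mathrm{cusp}}$
unless $\dim D_1=\dim D_2$. By Poincar\'e duality, it remains to treat a
$G_L$-linear map
$$
\phi:\Pi_1^{I_1}\otimes V_{\Pi_1}\to\Pi_2^{I_2}\otimes V_{\Pi_2},
$$
extended by zero on the other summands.

Suppose first that $\phi\neq0$ is $G_F$-linear. Then $V_{\Pi_1}\cong V_{\Pi_2}$,
so $\Pi_1$ and $\Pi_2$ are isomorphic at almost all places. The $G_F$-linear
maps form the irreducible Hecke bimodule $\Hom(\Pi_1^{I_1},\Pi_2^{I_2})$. By
Theorem \ref{thmMain}, and since the projectors onto the summands are Hecke
operators, it contains a non-zero algebraic element. So all its elements are
algebraic.

In general, $\Hom_{G_L}(V_{\Pi_1},V_{\Pi_2})$ has dimension at most one, so
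$G_F$ acts on $\phi$ by a character $\eta$ of finite order. A non-zero element
of this space matches the lines fixed by an open subgroup of the inertia group
at $\infty$. The decomposition group acts trivially on both lines, so $\eta$ is
trivial at $\infty$. We may enlarge $I_2$, since cycles can be pushed forward
again. By Theorem \ref{thmLRS}(i), there is then a non-zero $e\in H^0(X_2)$ on
which $G_F$ acts by $\eta^{-1}$. The trivial character occurs only once in
$H^0(X_2)$, so $G_F$ permutes the geometric components transitively and $e$
vanishes nowhere. The map $e\cdot\phi$ is $G_F$-linear, hence algebraic.
Multiplication by $e^{-1}$ is algebraic over $\bar F$, and so $\phi$ is as well.

Finally, $H^*(X_1\times X_2)$ is a semisimple $G_L$-module for every $L$. So the
Poincar\'e pairing is non-degenerate on Tate classes. These are algebraic, and
hence a numerically trivial cycle has class zero.
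\end{proof}

\begin{cor}
Let $D_1,D_2$ be division algebras of dimension $n^2$ which ramify at the same
places and remain division algebras at each of them. Let $I_1=I_2$ be prime to
these places. Then $X_1$ and $X_2$ have isomorphic motives over $F$, for
homological equivalence with coefficients in $\Ql$, whatever the local
invariants are.
\end{cor}
\begin{proof}
At a ramified place, a representation with a vector fixed by the units of the
maximal order is an unramified character. It corresponds to an unramified twist
of the Steinberg representation, independently of the local invariant. By
\cite{BR} and Theorem \ref{thmLRS}, $H^*(X_1)$ and $H^*(X_2)$ are therefore
isomorphic as graded $G_F$-modules. By Theorem \ref{thmTate}, an isomorphism and
its inverse are both algebraic.
\end{proof}


\end{document}
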